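\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\oP}{o_{\mathbb P}}
\newcommand{\wPi}{\widetilde{\Pi}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\sn}{\mathsf{s}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\title[Ginibre statistics under small random perturbations]{Non-selfadjoint Toeplitz operators, small random perturbations and Ginibre statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the local eigenvalue statistics of non-selfadjoint Berezin--Toeplitz operators with at least two degrees of freedom, under a Gaussian perturbation of arbitrarily small polynomial size. At most energies, the rescaled spectrum converges to the Ginibre point process.
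\vskip.4cm
\par\noindent\textsc{R\'esum\'e.}
Pour des op\'erateurs de Berezin--Toeplitz non auto-adjoints \`a au moins deux degr\'es de libert\'e, soumis \`a une tr\`es petite perturbation gaussienne, le spectre converge localement, pour la plupart des \'energies, vers le processus de Ginibre.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}\label{int}

The eigenvalues of a non-normal matrix can be moved a long way by a perturbation much smaller than the gaps between them \cite{TrEm}. When the perturbation is random, the new spectrum is often easier to describe than the old one.

On the macroscopic scale this is well understood. M.~Hager \cite{Ha} and M.~Hager and J.~Sj\"ostrand \cite{HaSj} proved that the eigenvalues of randomly perturbed semiclassical operators obey a Weyl law. For quantizations of compact phase spaces, such laws are due to T.~Christiansen and M.~Zworski \cite{ChZw}, M.~Vogel \cite{Vo20} and I.~Oltman \cite{Ol}. L.~No\"el \cite{No} has recently treated rough symbols.

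For Toeplitz matrices, E.B.~Davies and Hager \cite{DaHa} studied the Jordan block, and Sj\"ostrand and Vogel \cite{SjVo} the bidiagonal case; see \cite{BaPaZe} for general band matrices. In \cite{SjVo}, a Grushin problem reduces the characteristic polynomial to an effective Hamiltonian $E_{-+}$, which is a deterministic function plus a Gaussian term and a small error. The eigenvalues are then counted as zeros of a holomorphic function whose growth is known. This is the idea we build on.

The microscopic scale, that of the distance between neighbouring eigenvalues, has been studied for operators with one degree of freedom. Vogel \cite{Vo17} computed a two-point function for Hager's model, and A.~Basak and O.~Zeitouni \cite{BaZe} described the outliers of banded Toeplitz matrices. The closest result to ours is due to S.~Nonnenmacher and Vogel \cite{NoVo}. For pseudodifferential operators on the line perturbed by a random matrix, they identified the local limit as the zero set of the determinant of a finite matrix of Gaussian analytic functions. This process is not the Ginibre process. Their analysis relies on the effective Hamiltonian having bounded size. With $d\ge2$ degrees of freedom the size is of order $h^{1-d}$, and to our knowledge the local statistics have remained open.

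In random matrix theory, Ginibre statistics are known for matrices with independent entries and for many deformations of the Ginibre ensemble; see T.~Tao and V.~Vu \cite{TaVu15}, A.~Maltsev and M.~Osman \cite{MaOs}, S.~Dubova and K.~Yang \cite{DuYa} and L.~Zhang \cite{Zh}. In those results the norm of the random part exceeds the mean distance between eigenvalues. Here it is smaller than that distance by an arbitrarily large power of the dimension.

\medskip
We solve the problem for $d\geq 2$ and compact phase spaces. Let $X$ be a compact connected K\"ahler manifold of complex dimension $d$, with a prequantum line bundle $\mathcal L$ and normalized Liouville measure $\mu$. For $h=1/k$, let $\mathcal H$ be the space of holomorphic sections of $\mathcal L^k$. Its dimension is $N\asymp h^{-d}$. The Toeplitz operator $T_f$ is multiplication by $f$ followed by the orthogonal projection onto $\mathcal H$. Let
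\begin{equation}\label{int.1}
P=T_{p+hp_1},\qquad p\in C^\infty(X;\C),
\end{equation}
where $p_1$ may depend on $h$ but stays bounded in $C^\infty$. Its perturbation is
\begin{equation}\label{int.2}
P_\delta=P+\delta Q,\qquad N^{-K}\le\delta\le N^{-2}.
\end{equation}
Here $K\ge2$ is any fixed number, and the entries of $Q$ in an orthonormal basis are independent with law $\mathcal N_\C(0,1)$. We call matrices with such entries \emph{standard Gaussian}.

At a regular value $z$ of $p$, let $\rho(z)$ be the density of $p_*\mu$ with respect to the Lebesgue measure $L(dz)$. We put $\rho=0$ at critical values. When $\rho(z)>0$, let
\begin{equation}\label{int.3}
\ell=(\pi N\rho(z))^{-1/2},\qquad
\mathcal Z_{h,z}=\{(\lambda-z)/\ell;\ \lambda\in\sigma(P_\delta)\}.
\end{equation}
We count multiplicities and view $\mathcal Z_{h,z}$ as a point process, with the vague topology. The Ginibre process $\mathcal Z_{\rm Gin}$ is the determinantal process with kernel $\pi^{-1}\exp(w\overline{w'}-|w|^2/2-|w'|^2/2)$. It is the limit in law of the spectrum of a standard Gaussian $n\times n$ matrix as $n\to\infty$ \cite{Gi}.

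\begin{theo}\label{th1}
Let $d\ge2$ and assume that
\begin{equation}\label{int.4}
\{\Re p,\Im p\}\ne0\quad\text{almost everywhere on }X.
\end{equation}
Then $\rho$ is a probability density, and for every bounded continuous function $F$ on the space of point configurations,
\[
\int_{\{\rho>0\}}\big|\Ex F(\mathcal Z_{h,z})-\Ex F(\mathcal Z_{\rm Gin})\big|\,\rho(z)L(dz)\longrightarrow0,\qquad h\to0.
\]
\end{theo}

For real analytic $p$, \eqref{int.4} only says that the bracket is not identically zero. Under a nondegeneracy condition like that of \cite{NoVo}, no average over the energy is needed.

\begin{theo}\label{th2}
Let $d\ge2$ and let $z\in p(X)$ be such that $\{\Re p,\Im p\}$ has no zero on $p^{-1}(z)$. Then $\mathcal Z_{h,z}\to\mathcal Z_{\rm Gin}$ in law as $h\to0$.
\end{theo}

On the torus $\mathbf R^{2d}/\Z^{2d}$, in a basis of theta functions, the Toeplitz operator of a Fourier mode is a discrete phase space translation multiplied by a scalar $1+\mO(h)$. So \eqref{int.1} contains the finite difference operators with trigonometric coefficients, and we get:

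\begin{cor}\label{cor}
Let $d\ge2$ and let $V$ be a trigonometric polynomial on $\mathbf R^d/\Z^d$ whose imaginary part is not constant. The conclusion of Theorem \ref{th1} holds for the operator
\[
Pu(j)=\sum_{|j'-j|=1}u(j')+V(j/k)u(j)\quad\text{on }\ell^2\big((\Z/k\Z)^d\big),
\]
whose symbol is $p(x,\xi)=2\sum_\nu\cos2\pi\xi_\nu+V(x)$.
\end{cor}

No chaos is assumed here: $V$ may be a sum of functions of one variable. Some non-normality is necessary, since a perturbation as in \eqref{int.2} moves the eigenvalues of a normal matrix by $o(\ell)$. We do not treat non-Gaussian noise, and in Theorem \ref{th1} we do not prove convergence at each individual energy.

\medskip
The proof has three steps. Sections \ref{sing} and \ref{ener} show that the rotation, as $z$ varies, of the approximate kernels of $P-z$ and its adjoint accounts for the whole Weyl density. By Jensen's formula, the deterministic part of the effective Hamiltonian is then essentially frozen on the scale $\ell$ (Section \ref{grunp}). Finally, the Gaussian part contains an exactly standard Gaussian block of almost full size (Section \ref{grpp}), whose unitary invariance identifies the limit (Section \ref{zero}).

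Besides \cite{SjVo,HaSj}, several ingredients have precedents. The density \eqref{ener.2} is the regularized Brown density, see \cite{HaSch}. Orthogonal expansions of determinants in minors are used in \cite{BaZe,BoChGa}. A central limit theorem for a small random compression is the basis of \cite{TaVu10}. Zeros of determinants of Gaussian analytic matrices were studied by M.~Krishnapur \cite{Kr}.

\section{The symbol and its quantization}\label{symb}

We use the following standard facts \cite{BoGu,BoMeSc,MaMa}. We have $T_f^*=T_{\bar f}$ and $(T_fu|u)=\int f|u|^2d\mu$. For an orthonormal basis $(u_j)$ of $\mathcal H$,
\begin{equation}\label{symb.1}
\sum_j|u_j(x)|^2=N(1+\mO(h))\quad\text{uniformly on }X.
\end{equation}
There are bidifferential operators $C_j$ such that, in operator norm and uniformly for $f,g$ in bounded subsets of $C^\infty$,
\begin{equation}\label{symb.2}
T_fT_g\sim\sum_{j\ge0}h^jT_{C_j(f,g)},\qquad C_0(f,g)=fg,
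\end{equation}
and $C_1(f,g)-C_1(g,f)=-i\{f,g\}$. (This fixes our normalization of the bracket.) In particular, a product of Toeplitz operators is $\mO(h^\infty)$ if two of the symbols have disjoint supports. Moreover,
\begin{equation}\label{symb.3}
N^{-1}\tr(T_{f_1}\cdots T_{f_r})\to\int f_1\cdots f_r\,d\mu .
\end{equation}
Put $b=-i\{p,\bar p\}=-2\{\Re p,\Im p\}$. For $A=P-z$ we get
\begin{equation}\label{symb.4}
AA^*-A^*A=hT_b+\mO(h^2).
\end{equation}

The regular values of $p$ form an open set. Over this set, $\mu=\int\mu_z\,L(dz)$, where $\mu_z$ is a smooth measure on $\Sigma_z=p^{-1}(z)$. It depends continuously on $z$ and has mass $\rho(z)$. For a closed set $Y\subset X$ it follows that
\begin{equation}\label{symb.5}
\limsup_{t\to0}t^{-2}\mu\big(Y\cap\{|p-z|\le t\}\big)\le\pi\mu_z(Y).
\end{equation}

We call $z$ \emph{admissible} if it is a regular value, $\rho(z)>0$ and $\mu_z(\{b=0\})=0$. The map $p$ is a submersion wherever $b\ne0$, so the energy in Theorem \ref{th2} is admissible. Under \eqref{int.4}, the theorems of Sard and Fubini show that $p_*\mu=\rho\,L(dz)$, and that almost every $z$ with $\rho(z)>0$ is admissible.

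\section{Small singular values of the unperturbed operator}\label{sing}

Fix an admissible $z$ and put $A=P-z$. All estimates in this section are uniform for $p_1$ in bounded subsets of $C^\infty$. They therefore remain valid, uniformly, when $A$ is shifted by a scalar $\mO(h)$.

Let $s_1\le\dots\le s_N$ be the singular values of $A$. Choose orthonormal bases with $Au_j=s_jv_j$ and $A^*v_j=s_ju_j$. Fix $J\ge1$ and a threshold $\tau=\tau(h)$ with $\tau/h\to\infty$ and $\tau/h^{1/2}\to0$. We call $s_j$
\begin{itemize}
\item \emph{negligible} if $s_j\le h^J$,
\item \emph{intermediate} if $h^J<s_j\le\tau$.
\end{itemize}
Let $\Pi$ be the orthogonal projection onto the span of the $u_j$ with $s_j\le\tau$, and let $m$ be its rank. Let $\Pi_0$ be the projection onto the span of the $u_j$ with $s_j$ negligible. Define $\wPi$ and $\wPi_0$ in the same way from the $v_j$. Put
\[
E=\sum_{s_j>\tau}s_j^{-1}(\,\cdot\,|v_j)u_j,\qquad\text{so that}\quad EA=1-\Pi,\quad AE=1-\wPi .
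\]
Replacing $A$ by $A^*$ exchanges $u_j$ with $v_j$ and changes the sign of $b$.

\subsection{Number and localization}

\begin{prop}\label{sing1}
\begin{itemize}
\item[(i)] $\#\{j;\,s_j\le t\}\le CNt^2$ for $t\ge h^{1/2}$.
\item[(ii)] If $\chi\in C_0^\infty(\{b>0\})$, then $T_\chi\wPi$ and $T_\chi(\Pi-\Pi_0)$ are $\mO(h^\infty)$. If $\chi\in C_0^\infty(\{b<0\})$, the same is true of $T_\chi\Pi$ and $T_\chi(\wPi-\wPi_0)$.
\item[(iii)] There are $o(Nh)$ intermediate singular values. If $b$ has no zero on $\Sigma_z$, there are none for small $h$.
\end{itemize}
\end{prop}

\begin{proof}
(i) By \eqref{symb.2}, $\int|p-z|^2|u_j|^2d\mu=s_j^2+\mO(h)$. If $s_j\le t$ and $t\ge h^{1/2}$, at least half of the mass of $|u_j|^2$ therefore lies in $\{|p-z|\le Ct\}$. Sum over $j$ and use \eqref{symb.1} and \eqref{symb.5}.

(ii) We may assume that $\chi$ is real. Choose $\chi'\in C_0^\infty(\{b>0\};[0,1])$ equal to $1$ near $\operatorname{supp}\chi$. Let $s_j\le\tau$ and $f=T_\chi v_j$. Since $\int(1-\chi')|f|^2d\mu=\mO(h^\infty)$, \eqref{symb.4} gives
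\[
\|A^*f\|^2\ge h\int b|f|^2d\mu-Ch^2\|f\|^2\ge ch\|f\|^2-\mO(h^\infty)
\]
with $c>0$. On the other hand, $AA^*v_j=s_j^2v_j$ gives
\[
\|A^*f\|^2=s_j^2\|f\|^2-\tfrac12(Rv_j|v_j),\qquad R=[T_\chi,[T_\chi,AA^*]].
\]
By \eqref{symb.2}, $R=\mO(h^2)$ and $R=T_{\chi'}RT_{\chi'}+\mO(h^\infty)$. As $s_j^2=o(h)$, we obtain
\[
\|T_\chi v_j\|\le Ch^{1/2}\|T_{\chi'}v_j\|+\mO(h^\infty).
\]
Iteration with nested cutoffs shows that $T_\chi v_j=\mO(h^\infty)$. If $s_j$ is intermediate, it follows that
\[
T_\chi u_j=s_j^{-1}T_\chi A^*T_{\chi'}v_j+\mO(h^\infty)=\mO(h^\infty).
\]
The estimates are uniform in $j$, and $N=\mO(h^{-d})$. This proves the first assertion, and the second follows by symmetry.

(iii) Fix $\varepsilon>0$ and let $s_j$ be intermediate. By (ii), the mass of $|u_j|^2$ in $\{|b|\ge\varepsilon\}$ is $\mO(h^\infty)$. So at least a third of it lies in
\[
\{|p-z|\le Ch^{1/2}\}\cap\{|b|\le\varepsilon\}.
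\]
As in (i), the number of such $j$ is at most $CNh(\mu_z(\{|b|\le\varepsilon\})+o(1))$, with $C$ independent of $\varepsilon$. Now let $\varepsilon\to0$. If $b$ has no zero on $\Sigma_z$, the displayed set is empty for small $\varepsilon$ and $h$.
\end{proof}

\subsection{A trace formula}

\begin{prop}\label{sing2}
For $\chi\in C^\infty(X)$,
\begin{equation}\label{sing.1}
\tr\big(T_\chi(\Pi-\wPi)\big)=\pi Nh\Big(\int\chi b\,d\mu_z+o(1)\Big).
\end{equation}
Moreover, $m\asymp Nh$.
\end{prop}

\begin{proof}
For $\varepsilon>0$ put
\[
g_\varepsilon(\zeta)=\frac{\overline{\zeta-z}}{\max(|\zeta-z|^2,\varepsilon^2)},\qquad
E_\varepsilon=A^*\big(\max(AA^*,\varepsilon^2)\big)^{-1}.
\]
Proposition \ref{sing1}(i) and a dyadic decomposition give $\|E\|_{\rm tr}=\mO(N)$ and, for small $h$,
\[
\|E-E_\varepsilon\|_{\rm tr}\le\sum_{\tau<s_j\le\varepsilon}s_j^{-1}+\sum_{s_j\le\varepsilon}\varepsilon^{-2}s_j\le CN(h/\tau+\varepsilon).
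\]
Since $\Pi-\wPi=[A,E]$, the left hand side of \eqref{sing.1} equals
\[
\tr([T_\chi,A]E)=-ih\tr(T_{\{\chi,p\}}E)+\mO(h^2N).
\]
By \eqref{symb.3}, polynomial approximation and integration by parts,
\[
-\frac iN\tr(T_{\{\chi,p\}}E_\varepsilon)\to-i\int\{\chi,p\}g_\varepsilon(p)\,d\mu
=\int\chi b\,(\partial_{\bar\zeta}g_\varepsilon)(p)\,d\mu .
\]
The function $\partial_{\bar\zeta}g_\varepsilon$ is $\varepsilon^{-2}$ times the indicator of $\{|\zeta-z|<\varepsilon\}$. Letting $\varepsilon\to0$ gives \eqref{sing.1}.

The bound $m\le CNh$ is contained in Proposition \ref{sing1}(i). For the lower bound, choose $\chi$ supported in $\{b>0\}$ or in $\{b<0\}$ with $\int\chi b\,d\mu_z\neq0$, and use Proposition \ref{sing1}(ii).
\end{proof}

\subsection{Variation of the approximate kernels}

Put
\[
K_+=E\Pi,\qquad K_-=\wPi E,\qquad K_+^0=E\Pi_0,\qquad K_-^0=\wPi_0E .
\]
We shall see in \eqref{grunp.2} that $K_\pm$ are the derivatives in $z$ of the operators $E_\pm$ of a Grushin problem.

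\begin{prop}\label{sing3}
For every $\varepsilon>0$ there are operators $Z_\pm$ with $\|Z_\pm\|^2\le C_\varepsilon/h$ such that, for small $h$,
\begin{equation}\label{sing.2}
\sum_\pm\|K_\pm^0-Z_\pm\|_\HS^2\le\sum_\pm\|K^0_\pm\|_\HS^2-\pi N(\rho(z)-\varepsilon).
\end{equation}
If $b$ has no zero on $\Sigma_z$, then
\begin{equation}\label{sing.3}
\|K_+\|_\HS^2+\|K_-\|_\HS^2=\pi N\rho(z)+o(N).
\end{equation}
\end{prop}

\begin{proof}
Let $\varphi\in C_0^\infty(\{b>0\})$ be real and put $Z_+=h^{-1}A^*T_\varphi\Pi$. We have $\|AT_\varphi\Pi\|=\mO(\tau)=o(h^{1/2})$. So \eqref{symb.4} gives $\|Z_+\|^2=\mO(1/h)$ and
\[
\|Z_+\|_\HS^2=h^{-1}\tr(T_{\varphi^2b}\Pi)+o(N).
\]
By Proposition \ref{sing1}(ii),
\[
\tr(Z_+^*K_+^0)=h^{-1}\tr\big(\Pi T_\varphi(1-\wPi)\Pi_0\big)=h^{-1}\tr(T_\varphi\Pi)+\mO(h^\infty).
\]
Both traces are given by \eqref{sing.1}, because $\wPi$ contributes only $\mO(h^\infty)$ there. Hence
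\begin{equation}\label{sing.4}
\|K_+^0-Z_+\|_\HS^2=\|K_+^0\|_\HS^2-\pi N\int(2\varphi b-\varphi^2b^2)\,d\mu_z+o(N).
\end{equation}
We can choose $\varphi$ so that the integral is as close as we like to $\mu_z(\{b>0\})$. The same argument for $A^*$ treats $(K_-^0)^*$ and $\{b<0\}$. Adding the two results gives \eqref{sing.2}.

Now suppose that $b$ has no zero on $\Sigma_z$. Then $K_\pm^0=K_\pm$, and we can take $\varphi=1/b$ near $\Sigma_z\cap\{b>0\}$. Write
\[
K_+-Z_+=E(\Pi-AZ_+)-\Pi Z_+ .
\]
The last term is $h^{-1}A^*\wPi T_\varphi\Pi=\mO(h^\infty)$. By \eqref{symb.4},
\[
\Pi-AZ_+=T_{1-b\varphi}\Pi-h^{-1}A^*AT_\varphi\Pi+\mO(h).
\]
The function $1-b\varphi$ is the sum of a function supported in $\{b<0\}$ and a smooth multiple of $p-z$. Hence $T_{1-b\varphi}\Pi=\mO(\tau)$. Next,
\[
AT_\varphi\Pi=T_\varphi\wPi A+\mO(h)=\mO(h).
\]
Finally, \eqref{symb.4} gives $\|AE^*\|^2\le\|A^*E^*\|^2+Ch\|E\|^2\le Ch/\tau^2$, and $\|E\|\le1/\tau$. Altogether, $\|K_+-Z_+\|^2\le Ch/\tau^2$.

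The operator $K_+-Z_+$ has rank at most $m$, so
\[
\|K_+-Z_+\|_\HS^2\le CN(h/\tau)^2=o(N).
\]
Now \eqref{sing.4} and its analogue for $A^*$ give \eqref{sing.3}.
\end{proof}

\section{Choice of the energy}\label{ener}

From now on $d\ge2$. We fix $J$ so large that $h^J\le\delta/N$ for small $h$, and we put
\begin{equation}\label{ener.1}
\tau=h^{3/4},\qquad\eta=\delta\,(Nh)^{1/2}.
\end{equation}
Then $h^J/\eta=\mO(1/N)$, $N\eta/\tau\to0$ and $\delta N/\tau\to0$. At an admissible energy we also have $\ell=\mO(h)=o(\tau)$ and $m\to\infty$. These last two facts are where $d\ge2$ matters.

For $y>0$ consider the subharmonic function
\[
\Phi_y(z)=\ln\det\big(y^2+(P-z)^*(P-z)\big).
\]
Differentiating, and using $A(y^2+A^*A)^{-1}A^*=1-y^2(y^2+AA^*)^{-1}$, we find
\begin{equation}\label{ener.2}
\begin{split}
\sigma_y(z):=\partial_z\partial_{\bar z}\Phi_y
&=y^2\tr\big((y^2+A^*A)^{-1}(y^2+AA^*)^{-1}\big)\\
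&=\sum_{i,j}\frac{y^2|(u_i|v_j)|^2}{(y^2+s_i^2)(y^2+s_j^2)} .
\end{split}
\end{equation}
Since $\Phi_y(z)=N\ln|z|^2+o(1)$ as $z\to\infty$, the total mass does not depend on $y$:
\begin{equation}\label{ener.3}
\int_\C\sigma_y\,L(dz)=\pi N .
\end{equation}
Proposition \ref{sing3} shows that certain terms of \eqref{ener.2} already exhaust this mass. We use this to discard all the others.

\begin{prop}\label{ener1}
Assume \eqref{int.4}. Every sequence of values $h\to0$ has a subsequence along which almost every admissible $z$ has the following properties.
\begin{itemize}
\item[(a)] The relation \eqref{sing.3} holds.
\item[(b)] For any operators $0\le\Lambda\le1$ with $\tr\Lambda=o(Nh)$,
\[
\|K_+\Lambda^{1/2}\|_\HS^2+\|\Lambda^{1/2}K_-\|_\HS^2=o(N).
\]
\item[(c)] For every $R>0$,
\[
\frac1{2\pi}\int_0^{2\pi}\Phi_\eta(z+\ell Re^{i\theta})\,d\theta-\Phi_\eta(z)\to R^2 .
\]
\end{itemize}
\end{prop}

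\begin{proof}
Let $K'_\pm$ be the operators $K_\pm^0$ formed with the larger threshold $\tau'=h^{5/8}$. Let $\mathcal M$ be the set of pairs $(i,j)$ for which one of $s_i,s_j$ is at most $h^J$ and the other exceeds $\tau'$. Put
\[
g_h(z)=\frac1{\pi N}\sum_\pm\|K'_\pm\|_\HS^2
=\frac1{\pi N}\sum_{(i,j)\in\mathcal M}\frac{|(u_i|v_j)|^2}{\max(s_i,s_j)^2}.
\]
By \eqref{sing.2}, $\liminf g_h\ge\rho$ almost everywhere. So $(\rho-g_h)_+\to0$ in $L^1(\C)$ by dominated convergence.

Let $y=\eta$ or $y=\tau$. Then $h^J/y\to0$ and $y/\tau'\to0$. The terms of \eqref{ener.2} indexed by $\mathcal M$ therefore add up to $(1+o(1))\pi Ng_h$, uniformly in $z$. Let $\pi Nr_y\geq0$ be the sum of the other terms. From \eqref{ener.3} and $\int\rho\,L(dz)=1$ we conclude that
\begin{equation}\label{ener.4}
g_h\to\rho,\qquad r_y\to0,\qquad\frac{\sigma_y}{\pi N}\to\rho\qquad\text{in }L^1(\C).
\end{equation}

The matrix coefficients of $K'_\pm$ form a subset of those of $K_\pm$. When $s_i\le\tau<s_j$, we have $\tau^2(\tau^2+s_i^2)^{-1}(\tau^2+s_j^2)^{-1}\ge(4s_j^2)^{-1}$. Hence
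\[
\sum_\pm\|K_\pm-K'_\pm\|_\HS^2\le4\pi Nr_\tau .
\]
Pass to a subsequence along which $g_h\to\rho$ and $r_\tau\to0$ almost everywhere. This gives (a).

At such a point, \eqref{sing.2} with the threshold $\tau'$ also shows that $\|K_\pm-Z_\pm\|_\HS^2\le C\varepsilon N$ for small $h$. The expression in (b) is therefore at most $C\varepsilon N+C_\varepsilon h^{-1}\tr\Lambda$, and (b) follows.

By Green's formula, the left hand side in (c) equals
\[
\frac2\pi\int_{|\zeta|<\ell R}\ln\frac{\ell R}{|\zeta|}\,\sigma_\eta(z+\zeta)\,L(d\zeta).
\]
With $\pi N\rho$ in place of $\sigma_\eta$ this tends to $R^2$, since $\rho$ is continuous at $z$. For a sufficiently large integer $\nu$, the error made in this replacement is at most
\[
2N\int_{|\zeta|<\nu N^{-1/2}}\ln\frac{\nu N^{-1/2}}{|\zeta|}\,
\Big|\Big(\frac{\sigma_\eta}{\pi N}-\rho\Big)(z+\zeta)\Big|\,L(d\zeta).
\]
For fixed $\nu$, this function of $z$ tends to $0$ in $L^1$ by \eqref{ener.4}. Along a further subsequence it tends to $0$ almost everywhere, for all $\nu$ at once.
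\end{proof}

In Sections \ref{grunp} and \ref{grpp} we fix $z$ and let $h\to0$ in one of two situations.
\begin{itemize}
\item[Case I.] $b$ has no zero on $\Sigma_z\neq\emptyset$.
\item[Case II.] $z$ is admissible, and $h$ runs through a sequence along which (a), (b) and (c) hold.
\end{itemize}

\section{Grushin problem for the unperturbed operator}\label{grunp}

\subsection{The effective Hamiltonian}

Put $A(w)=P-z-\ell w$. All estimates below are uniform for $w$ in any fixed bounded subset of $\C$.

Use the basis $(u_j)$ in the source and the basis $(v_j)$ in the target. Write $A(w)$ in blocks $A_{ij}(w)$, where the index $1$ refers to $s_j\le\tau$ and the index $2$ to $s_j>\tau$. Since $\ell=o(\tau)$, we have $\|A_{22}(w)^{-1}\|\le2/\tau$.

Let $R_+=\Pi$ and let $R_-$ be the inclusion of $\operatorname{Ran}\wPi$ in $\mathcal H$. Then
\[
\begin{pmatrix}A(w)&R_-\\R_+&0\end{pmatrix}^{-1}
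=\begin{pmatrix}A_{22}^{-1}&E_+\\E_-&E_{-+}\end{pmatrix},\qquad
E_+=\begin{pmatrix}1\\e_+\end{pmatrix},\quad E_-=(1\ \ e_-),
\]
where
\[
e_+=-A_{22}^{-1}A_{21},\qquad e_-=-A_{12}A_{22}^{-1},\qquad
S:=-E_{-+}=A_{11}-A_{12}A_{22}^{-1}A_{21}.
\]
Equivalently,
\begin{equation}\label{grunp.1}
\begin{pmatrix}1&e_-\\0&1\end{pmatrix}A(w)\begin{pmatrix}1&0\\e_+&1\end{pmatrix}
=\begin{pmatrix}S&0\\0&A_{22}\end{pmatrix}.
\end{equation}
All these matrices are holomorphic in $w$, and $S(0)=\operatorname{diag}(s_j)_{j\le m}$.

Put $k_\pm=\ell K_\pm$. A Neumann series gives
\[
e_+=(1+\mO(\ell/\tau))wk_+,\qquad e_-=wk_-(1+\mO(\ell/\tau)).
\]
By \eqref{sing.3}, which holds in both cases,
\begin{equation}\label{grunp.2}
\|e_\pm(w)-wk_\pm\|_\HS\to0,\qquad\|k_\pm\|\to0,\qquad\sum_\pm\|k_\pm\|_\HS^2\to1 .
\end{equation}

The matrix $A(w)$ has at least $m$ singular values below $2\tau$. Apply Proposition \ref{sing1}(iii) to it, with the threshold $2\tau$. Together with \eqref{grunp.1}, this gives:
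\begin{equation}\label{grunp.3}
\text{all but $o(m)$ singular values of $S(w)$ are at most $4h^J$.}
\end{equation}
In Case I there are no exceptions in \eqref{grunp.3}.

\subsection{Estimates on the effective Hamiltonian}

The remaining singular values of $S(w)$ may be much larger than the noise, and we have no formula for them. Instead we show that the graph of $S(w)/\eta$ hardly moves.

For $j\le m$, put $\theta_j=0$ if $s_j$ is negligible and $\theta_j=\arctan(s_j/\eta)$ otherwise. Let $\cc=\operatorname{diag}(\cos\theta_j)$ and $\sn=\operatorname{diag}(\sin\theta_j)$, and define
\[
\Gamma(w)=\cc+\eta^{-1}S(w)\sn,\qquad
\Theta(w)=\Gamma(w)^{-1}\big(\eta^{-1}S(w)\cc-\sn\big).
\]
Wherever $\Gamma$ is invertible, we have an identity between $m\times2m$ matrices:
\begin{equation}\label{grunp.4}
(1\ \ \eta^{-1}S)=\Gamma\,(1\ \ \Theta)\begin{pmatrix}\cc&\sn\\-\sn&\cc\end{pmatrix}.
\end{equation}
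The last factor is unitary.

\begin{prop}\label{grunp1}
On every fixed disc, $\Gamma(w)$ is invertible for small $h$, and $\|\Theta(w)\|_\HS\to0$ uniformly.
\end{prop}

\begin{proof}
In Case I we have $\Gamma=1$ and $\Theta=S/\eta$, so the claim follows from \eqref{grunp.3}. Consider Case II. We first prove that
\begin{equation}\label{grunp.5}
\Phi_\eta(z+\ell w)=\ln|\det A_{22}|^2+\ln\det(\eta^2+S^*S)+|w|^2+o(1).
\end{equation}

In the quadratic form $\eta^2|\xi|^2+|A(w)\xi|^2$, substitute $\xi=(x,\,e_+x+A_{22}^{-1}y)$. The Jacobian accounts for the first term on the right of \eqref{grunp.5}, and the form becomes
\[
\eta^2|x|^2+\eta^2|e_+x+A_{22}^{-1}y|^2+|Sx-e_-y|^2+|y|^2 .
\]
Dropping $A_{22}^{-1}y$ changes this form by a factor $1+\mO(\eta/\tau)$. It thus changes the logarithm of its determinant by $\mO(N\eta/\tau)=o(1)$. After completing the square in $y$, the determinant of the new form is
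\[
\det(1+e_-^*e_-)\,\det\big(\eta^2(1+e_+^*e_+)+S^*(1+e_-e_-^*)^{-1}S\big).
\]
By \eqref{grunp.2}, the logarithm of the first factor is $\|e_-\|_\HS^2+o(1)$. With $H=\eta^2+S^*S$, the second factor is $\det H\,\det(1+W)$, where
\[
W=H^{-1/2}\big(\eta^2e_+^*e_+-S^*e_-e_-^*(1+e_-e_-^*)^{-1}S\big)H^{-1/2}.
\]
Here $\|W\|=o(1)$ and $\|W\|_{\rm tr}=\mO(1)$. Hence $\ln\det(1+W)=\tr W+o(1)$.

The operators $\Lambda_+=1-\eta^2H^{-1}$ and $\Lambda_-=SH^{-1}S^*$ lie between $0$ and $1$. Their traces are $o(m)$ by \eqref{grunp.3}. So (b) and \eqref{grunp.2} give
\[
\big|\tr W-\|e_+\|_\HS^2\big|\le\|e_+\Lambda_+^{1/2}\|_\HS^2+\|\Lambda_-^{1/2}e_-\|_\HS^2=o(1).
\]
Since $\|e_+\|_\HS^2+\|e_-\|_\HS^2=|w|^2+o(1)$, this proves \eqref{grunp.5}.

Put $v(w)=\ln\det(1+\eta^{-2}SS^*)$. This function is subharmonic by the Cauchy--Binet formula. Let $M_R$ denote the mean over the circle $|w|=R$. The first term on the right of \eqref{grunp.5} is harmonic, so (c) implies
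\[
M_Rv-v(0)\to0\quad\text{for every }R>0.
\]
By \eqref{grunp.4},
\[
\psi:=v-\ln|\det\Gamma|^2=\ln\det(1+\Theta\Theta^*)\ge0 .
\]
The matrix $\Theta(0)$ is diagonal. Its entries are $s_j/\eta$ at the negligible indices and $0$ elsewhere, so $\psi(0)\to0$. If $w_\nu$ are the zeros of $\det\Gamma$ in $|w|<R$, Jensen's formula gives
\[
M_R\psi+2\sum_\nu\ln\frac R{|w_\nu|}=M_Rv-v(0)+\psi(0)\to0 .
\]
All the terms on the left are nonnegative, and $R$ is arbitrary. Hence, for small $h$, $\det\Gamma$ has no zero in a given disc. On that disc $\psi$ is subharmonic and nonnegative, and its circular means tend to $0$. So $\psi\to0$ locally uniformly. Finally, $\psi\ge\ln(1+\|\Theta\|_\HS^2)$.
\end{proof}

\section{Grushin problem for the perturbed operator}\label{grpp}

\subsection{The Gaussian term}

In the bases $(u_j)$ and $(v_j)$, the matrix of $Q$ is again standard Gaussian. Put $G=Q_{11}$. With probability tending to $1$, the other three blocks have norm at most $3N^{1/2}$, and we work on this event. Then $A_{22}+\delta Q_{22}$ is invertible, with inverse $\mO(1/\tau)$.

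Apply the two triangular matrices of \eqref{grunp.1} to $A(w)+\delta Q$ and take a Schur complement. We see that the points of $\mathcal Z_{h,z}$ in a fixed disc are the zeros of
\begin{equation}\label{grpp.1}
\det\big(S(w)+\delta(G+D(w))\big),
\end{equation}
where
\[
\begin{split}
D={}&e_-Q_{21}+Q_{12}e_++e_-Q_{22}e_+\\
&-\delta(Q_{12}+e_-Q_{22})(A_{22}+\delta Q_{22})^{-1}(Q_{21}+Q_{22}e_+).
\end{split}
\]
The function $D$ is independent of $G$.

We write $\oP$ and $\mO_{\mathbb P}$ for estimates that hold in probability. The last term in $D$ has norm $\mO(\delta N/\tau)=o(1)$. For deterministic matrices $a,a'$ and a standard Gaussian matrix $Q'$, we have $\Ex\|aQ'a'\|_\HS^2=\|a\|_\HS^2\|a'\|_\HS^2$. Apply this to the other terms of $D$, using \eqref{grunp.2} and Cauchy's formula on a larger circle. We get
\begin{equation}\label{grpp.2}
\sup_{|w|\le R}\|D(w)-wD_1\|_\HS=\oP(\sqrt m),\qquad D_1=k_-Q_{21}+Q_{12}k_+ .
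\end{equation}

The Gaussian vector $D_1\in\C^{m\times m}$ has a covariance operator of trace $m(1+o(1))$ and of norm $o(1)$. Moreover,
\[
\Ex\tr\big((k_-Q_{21}Q_{21}^*k_-^*)^2\big)=m^2\tr\big((k_-k_-^*)^2\big)+m\|k_-\|_\HS^4=o(m^2),
\]
and similarly for $Q_{12}k_+$. It follows that
\begin{equation}\label{grpp.3}
\|D_1\|_\HS^2=m(1+\oP(1)),\qquad\|D_1\|=\oP(\sqrt m).
\end{equation}

Let $\vartheta=\eta/\delta\asymp\sqrt m$. By \eqref{grunp.4}, the matrix in \eqref{grpp.1} equals $\delta\Gamma(w)M(w)$, where
\begin{equation}\label{grpp.4}
M(w)=\cc G+\vartheta\sn+\cc D+\Theta\big(\vartheta\cc-\sn(G+D)\big).
\end{equation}
So we may study the zeros of $\det M$. By Proposition \ref{grunp1} and $\|G\|=\mO_{\mathbb P}(\sqrt m)$, the last term in \eqref{grpp.4} has Hilbert--Schmidt norm $\oP(\sqrt m)$.

\subsection{Elimination of the intermediate singular values}

Let $n$ and $t$ be the numbers of negligible and of intermediate singular values of $A$. Then $m=n+t$ and $t=o(m)$. We mark the corresponding groups of rows or columns by $0$ and $I$. In Case I, $t=0$ and all terms below that involve $I$ are absent.

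On the negligible indices, $\sn=0$ and $\cc=1$. The two groups of rows of $M$ are therefore
\[
M_0(w)=G_0+Y_0(w),\qquad M_I(w)=R_0+R_1(w),\qquad R_0=(\cc G+\vartheta\sn)_I,
\]
where $Y_0$, $R_0$ and $R_1$ depend only on $G_I$ and $D$. In particular, they are independent of $G_0$.

Let $\Lambda$ be the projection onto the intermediate indices. By (b),
\[
\Ex\|(D_1)_I\|_\HS^2=m\|\Lambda k_-\|_\HS^2+t\|k_+\|_\HS^2=o(m).
\]
Consequently, uniformly on discs,
\begin{equation}\label{grpp.5}
\|R_1(w)\|_\HS=\oP(\sqrt m),\qquad\|Y_0(w)-w(D_1)_0\|_\HS=\oP(\sqrt m).
\end{equation}

Since $t=o(n)$, the usual bounds for Gaussian matrices give $\|G_{II}\|=\oP(\sqrt m)$ and $\|G_{I0}G_{I0}^*-n\|=\oP(n)$. Hence
\[
R_0R_0^*=(n\cc^2+\vartheta^2\sn^2)_{II}+\oP(m)\ge m/C
\]
with probability tending to $1$.

Choose a unitary matrix $(F_0\ F_1)$, depending measurably on $G_I$, such that the $n$ columns of $F_0$ span $\ker R_0$. Then $\|(R_0F_1)^{-1}\|=\mO(m^{-1/2})$. By \eqref{grpp.5}, the same bound holds for the inverse of $M_I(w)F_1$, with probability tending to $1$. Multiply $M$ on the right by $(F_0\ F_1)$ and take a Schur complement. The zeros of $\det M$ are then those of $\det(G'+Y(w))$, where
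\[
G'=G_0F_0,\qquad Y=Y_0F_0-(G_0+Y_0)F_1(M_IF_1)^{-1}R_1F_0 .
\]
Conditionally on $G_I$, $Q_{12}$, $Q_{21}$ and $Q_{22}$, the matrices $G_0F_0$ and $G_0F_1$ are independent and standard Gaussian. Thus $G'$ is standard Gaussian and independent of $Y$.

By \eqref{grpp.5}, the second term in $Y$ has Hilbert--Schmidt norm $\oP(\sqrt m)$. So $Y(w)=wB+\oP(\sqrt m)$ in that norm, where $B=(D_1)_0F_0$. Since $F_1$ is independent of $D_1$, (b) gives
\[
\Ex\big(\|D_1F_1\|_\HS^2\,\big|\,G_I\big)=t\|k_-\|_\HS^2+m\|k_+F_1\|_\HS^2=o(m).
\]
Therefore $\|B\|_\HS^2=\|D_1\|_\HS^2+\oP(m)$. Together with \eqref{grpp.3}, this proves:

\begin{prop}\label{grpp1}
Fix $R>0$. With probability tending to $1$, the points of $\mathcal Z_{h,z}$ in $|w|<R$ are the zeros of $\det(G'+Y(w))$, counted with multiplicity. Here $n\to\infty$, and $G'$ is a standard Gaussian $n\times n$ matrix independent of $(Y,B)$. The function $Y$ is holomorphic, and in probability
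\begin{equation}\label{grpp.6}
\sup_{|w|<R}\frac{\|Y(w)-wB\|_\HS}{\sqrt n}\to0,\qquad
\frac{\|B\|_\HS^2}n\to1,\qquad\frac{\|B\|}{\sqrt n}\to0 .
\end{equation}
\end{prop}

On the exceptional event, which does not involve $G'$, we set $Y(w)=w$ and $B=1$.

\section{Local statistics of the eigenvalues}\label{zero}

\subsection{Zeros of a Gaussian determinant}

\begin{prop}\label{zero1}
Let $G_n$ be a standard Gaussian $n\times n$ matrix. Let $Y=Y_n$ and $B=B_n$ be deterministic, with $Y$ holomorphic in $|w|<R$, and assume \eqref{grpp.6}. Then the zeros of $\det(G_n+Y(w))$ converge in law to the restriction of $\mathcal Z_{\rm Gin}$ to $|w|<R$.
\end{prop}

\begin{proof}
We show that the limit does not depend on $Y$, and then take $Y(w)=-w$.

Write
\[
G_n=n^{-1/2}U\operatorname{diag}(\lambda_j)V^*,\qquad\lambda_1\le\dots\le\lambda_n,
\]
where $U$ and $V$ are Haar distributed, and $U$, $V$, $(\lambda_j)$ are independent. The variable $\lambda_1^2$ is exponential with mean $1$ \cite{Ed}.

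Deleting $l\geq1$ columns of $G_n$ gives a matrix $G''$ with $\Ex\tr(G''^*G'')^{-1}=(n-l)/l$. Indeed, each diagonal entry of this inverse is the reciprocal of the squared norm of a standard Gaussian vector in $\C^{l+1}$. By interlacing of singular values,
\begin{equation}\label{zero.1}
\Ex\sum_{j>l}\lambda_j^{-2}\le1/l .
\end{equation}

Put $\Omega(w)=\sqrt n\,U^*Y(w)V$, and expand in principal minors:
\begin{equation}\label{zero.2}
f_n(w):=\frac{\det(G_n+Y(w))}{\det G_n}=\sum_{I\subset\{1,\dots,n\}}\frac{\det\Omega_I(w)}{\prod_{j\in I}\lambda_j}.
\end{equation}
The law of $U$ is invariant under right multiplication by diagonal unitary matrices. So the minors $\det\Omega_I(w)$ are pairwise orthogonal in $L^2$. For $|I|=r\geq1$, Schur orthogonality on the $r$th exterior power gives
\[
\Ex|\det\Omega_I|^2=n^r\binom nr^{-2}\|\wedge^rY\|_\HS^2
\le n^r\Big(\frac rn\Big)^{2r}\frac{\|Y\|_\HS^{2r}}{r!}\le C_0^r\,r!,
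\]
where $C_0=e^2(R^2+1)$ and $n$ is large.

Let $f_{n,l}$ be the part of \eqref{zero.2} with $I\subset\{1,\dots,l\}$, and put $x_j=C_0\lambda_j^{-2}$. Using $r!=\int_0^\infty y^re^{-y}dy$, we get
\[
\Ex\big(|f_n(w)-f_{n,l}(w)|^2\,\big|\,\lambda\big)
\le\Big(\sum_{j>l}x_j\Big)\int_0^\infty ye^{-y}\prod_j(1+yx_j)\,dy .
\]
Given $\varepsilon>0$, there are $l_0$ and $C_1$, independent of $n$, such that $x_1\le C_1$ and $\sum_{j>l_0}x_j\le1/2$ with probability at least $1-\varepsilon$. On this event the integral is at most
\[
\int_0^\infty ye^{-y/2}(1+C_1y)^{l_0}dy<\infty .
\]
Now use \eqref{zero.1} and Cauchy's formula. For every $R'<R$ we obtain
\begin{equation}\label{zero.3}
\sup_{|w|\le R'}|f_n-f_{n,l}|\to0\quad\text{in probability as }l\to\infty,
\end{equation}
uniformly for large $n$.

Next fix $l$. The upper left $l\times l$ corner of $\sqrt n\,U^*(Y(w)-wB)V$ has mean square $o(1)$. Let $V_1,\dots,V_l$ be the first columns of $V$. The inner product $(BV_i|BV_j)$ has mean $\delta_{ij}\|B\|_\HS^2/n$ and variance
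\[
\mO(n^{-2})\tr\big((B^*B)^2\big)=o(1).
\]
So the vectors $BV_j$ are asymptotically orthonormal. A corner of fixed size of a Haar unitary matrix, multiplied by $\sqrt n$, converges in law to a standard Gaussian matrix. Conditioning on $V$, we conclude that the $l\times l$ corner of $\Omega(w)$ converges in law to $wg$, locally uniformly in $w$. Here $g$ is standard Gaussian, and the corner is independent of $(\lambda_j)$.

The variables $\lambda_j^{-1}$ are tight. Hence the laws of $f_{n,l}$ are tight, and they are asymptotic to those of
\[
w\mapsto\det\big(1+w\operatorname{diag}(\lambda_1^{-1},\dots,\lambda_l^{-1})\,g\big),
\]
which do not involve $Y$.

The choice $Y(w)=-w$, $B=-1$ satisfies \eqref{grpp.6}. It gives the function $f_n^0(w)=\det(1-wG_n^{-1})$. By \eqref{zero.3}, the laws of $f_n$ and of $f_n^0$ are tight in the space of holomorphic functions on $|w|<R$, and their Prokhorov distance tends to $0$. Along a subsequence they therefore have a common limit $f$, and $f(0)=1$.

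By Hurwitz's theorem, the zeros of $f_n$ and those of $f_n^0$ both converge in law to the zeros of $f$. The zeros of $f_n^0$ are the eigenvalues of $G_n$, which converge to $\mathcal Z_{\rm Gin}$. Every subsequence has a further subsequence of this kind, so the proposition follows.
\end{proof}

\subsection{End of the proof}

In Proposition \ref{grpp1}, the convergence \eqref{grpp.6} holds almost surely along a subsequence of any given subsequence. Condition on $(Y,B)$ and apply Proposition \ref{zero1}. Since $R$ is arbitrary, we get $\mathcal Z_{h,z}\to\mathcal Z_{\rm Gin}$ in law, in Case I as well as in Case II. Case I is Theorem \ref{th2}.

Finally, assume \eqref{int.4}. By Proposition \ref{ener1}, every sequence $h\to0$ has a subsequence along which Case II applies to almost every $z$ with $\rho(z)>0$. Along this subsequence, the integral in Theorem \ref{th1} tends to $0$ by dominated convergence. It therefore tends to $0$ as $h\to0$, which proves Theorem \ref{th1}.

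\end{document}
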